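\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[british]{babel}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1: #2.}\par}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\e}{\epsilon}
\newcommand{\sg}{\sigma}
\newcommand{\cn}[1]{N_\de({#1})}
\newcommand{\gr}{\mathsf{g}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[The asymmetric discretised ring theorem]{Polynomial bounds in the asymmetric discretised ring theorem}
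\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the gain in the asymmetric discretised ring theorem is at least $\ka^{O(1)}(1-\sg)$ and, for $\sg\geq1/2$, at most $\ka^{3-o(1)}(1-\sg)$. The lower bound comes from a polynomial decay exponent in Bourgain's theorem on multiplicative convolutions.
\end{abstract}
\maketitle

\section{Introduction}
Our main result is a quantitative form of the asymmetric discretised ring theorem.

\begin{theorem}\label{thm.main}
There is an absolute constant $M$ with the following property. Let $0<\ka\leq1/2$, $0<\de<1$ and $K\geq1$. Let $A,B,C\subset[1,2]$ be non-empty and $\de$-separated, and let $B,C$ be $(\de,\ka,K)$-sets. Then
\[
\cn{A+B}+\cn{AC}\leq K|A|\quad\Longrightarrow\quad |A|\gtrsim_\ka K^{-\ka^{-M}}\de^{-1}.
\]
In particular, let $0<\sg<1$ and $0<\e<\ka^M(1-\sg)$. If $|A|\leq\de^{-\sg}$, the sets $B,C$ are $(\de,\ka,\de^{-\e})$-sets, and $\de$ is small enough, then
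\begin{equation}\label{eq.result}
\cn{A+B}+\cn{AC}>\de^{-\e}|A|.
\end{equation}
\end{theorem}

We write $N_\de$ for the $\de$-covering number; the remaining notation is in Section \ref{sec.prelim}. O'Regan \cite{OR} recently proved \eqref{eq.result} with an unspecified $\e=\e(\ka,\sg)>0$. Taking $A$ to be an interval shows that one cannot beat $\e=\ka(1-\sg)$, and one might expect this to be the right order. It is not.

\begin{theorem}\label{thm.example}
There is an absolute constant $M'$ with the following property. Let $\ka>0$ be sufficiently small, let $1/2\leq\sg<1$, and put $\e=M'(1-\sg)\ka^3\log^2(1/\ka)$. For arbitrarily small $\de$ there are $\de$-separated $A,B,C\subset[1,2]$ such that $|A|=\de^{-\sg}$, the sets $B,C$ are $(\de,\ka,\de^{-\e})$-sets, and \eqref{eq.result} fails.
\end{theorem}

For small $\ka$ and $\sg\geq1/2$, the best exponent in \eqref{eq.result} therefore satisfies
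\[
\ka^M\leq\frac{\e(\ka,\sg)}{1-\sg}\leq M'\ka^3\log^2(1/\ka).
\]
This settles the order in $\sg$ and shows that the dependence on $\ka$ is polynomial. We do not determine the correct power of $\ka$: our $M$ is effective, but large.

The symmetric theorem goes back to Bourgain \cite{B03} and Bourgain and Gamburd \cite{BG}. As noted in \cite{OR}, the range $2\ka>\sg$ follows from the $ABC$ theorem of Orponen and Shmerkin \cite{ABC}. For finite sets the asymmetric problem was introduced by Bourgain \cite{B05}, and quantitative versions are due to Shkredov \cite{Shk} and Murphy \cite{Mur}. There the gain is exponentially small in $\log|A|/\log|B|$.

The argument of \cite{OR} rests on Bourgain's Fourier decay theorem for multiplicative convolutions \cite[Theorem 6]{B10}. The best explicit decay exponent we know of is $\exp(-O(1/\ka))$, due to Orponen, de Saxc\'e and Shmerkin \cite{ODS}, and the deduction in \cite{OR} loses a further exponential. We remove both losses. Most of the work goes into the following.

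\begin{theorem}\label{thm.fourier}
There is an absolute constant $M$ with the following property. Let $0<\ka\leq1/2$, $\tau=\ka^M$ and $n\geq\ka^{-M}$, and let $\de$ be small enough in terms of $\ka$ and $n$. If $\mu_0,\ldots,\mu_n$ are $(\de,\ka,\de^{-\tau})$-measures on $[1,2]$ and $\de^{-1}\leq|\xi|\leq2\de^{-1}$, then
\[
\int|\widehat{\mu_0}(\xi x_1\cdots x_n)|^2\,d\mu_1(x_1)\cdots d\mu_n(x_n)\leq\de^\tau.
\]
In particular, $|(\mu_0\boxtimes\cdots\boxtimes\mu_n)^\wedge(\xi)|\leq\de^{\tau/2}$.
\end{theorem}

We use more factors than \cite{ODS}, where $O(1/\ka)$ suffice.

\subsection*{Method and sources}
Flattening arguments such as that of \cite{ODS} gain about $\ka$ in dimension each time the number of summands is doubled, and so need exponentially many summands. We show that polynomially many dilates $sB$ already have a sum of nearly full dimension (Proposition \ref{prop.core}). For $z$ close to $1$, a short integer polynomial in $z$ can imitate multiplication by an exponentially large integer, at a prescribed scale. Large integer coefficients produce an approximate additive group. From this we extract one which is also almost invariant under many dilations, and a single application of a projection theorem \cite{OS,RW} finishes the proof.

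Several ideas are borrowed. The sampling argument is that of Croot and Sisask \cite{CS}. The use of sums, fibres and minimisers of an entropy functional comes from Gowers, Green, Manners and Tao \cite{GGMT}. Conditioning on linear forms is modelled on channel polarisation \cite{Ar}, and the resampling step on stability arguments in learning theory \cite{BE}. Lemma \ref{lem.poly} combines the Prouhet--Tarry--Escott pigeonhole argument with the rounding used in sigma--delta quantisation \cite{DD}. Theorem \ref{thm.example} builds on the number field construction of Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}.

\section{Preliminary definitions and results}\label{sec.prelim}
\subsection*{Notation and non-concentration}
For a non-empty bounded $E\subset\R$, put $h_r(E)=\log N_r(E)/\log(1/r)$, and abbreviate $h=h_\de$. We write $xE$ for a dilate, $E^{[k]}$ for the $k$-fold sumset, and $E^{(k)}$ for the $k$-fold product set. We call $E$ a \emph{$(\de,\ka,K)$-set} if $\cn{E\cap B(x,r)}\leq Kr^\ka\cn E$ for all $x$ and all $\de\leq r\leq1$. A probability measure $\mu$ is a \emph{$(\de,\ka,K)$-measure} if $\mu(B(x,r))\leq Kr^\ka$ in the same range. We set $\widehat\mu(\xi)=\int e^{-2\pi i\xi x}d\mu(x)$, and $\boxtimes$ is multiplicative convolution.

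Throughout, $0<\ka\leq1/2$ is fixed and $\eta=\ka/100$. A number depending only on $\ka$ is \emph{polynomial} if it lies between $\ka^{M_0}$ and $\ka^{-M_0}$ for an absolute constant $M_0$. Implicit constants, $o(1)$ terms and the meaning of `small scale' may depend on any fixed parameters, but not on the scale, the sets, or $K$. All real sets and random variables are bounded by such a constant. Thus $h(E)\leq1+o(1)$, and dilation by a factor $\sim1$ changes $h(E)$ by $o(1)$.

\subsection*{Sumsets}
We use the Pl\"unnecke--Ruzsa inequality in the following form, see \cite{KS}. If $X,E_1,\ldots,E_k$ are finite non-empty subsets of an abelian group and $|X+E_i|\leq K_i|X|$, then some $X'\subset X$ with $|X'|\geq|X|/2$ satisfies
\begin{equation}\label{eq.PR}
|X'+E_1+\cdots+E_k|\lesssim_k K_1\cdots K_k|X|.
\end{equation}
By Ruzsa's triangle inequality, for any choice of signs,
\begin{equation}\label{eq.signs}
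|\pm E_1\pm\cdots\pm E_k|\lesssim_k(K_1\cdots K_k)^2|X|.
\end{equation}
Rounding to $\de\Z$ gives the same statements for covering numbers. Put $\gr(E;X)=h(X+E)-h(X)\geq0$. Ruzsa's inequality $|X+E||F|\leq|X+F||F+E|$ gives
\begin{equation}\label{eq.trans}
\gr(E;X)\leq\gr(E;F)+\gr(F;X)+o(1).
\end{equation}

The next lemma is the pigeonhole step of \cite{CS}.

\begin{lemma}\label{lem.CS}
Let $S,C\subset(0,\infty)$ be finite with $|SC^{(L)}|\leq K|S|$, and let $\nu$ be a probability measure on $C$. Let $\cL\subset S^r$ with $|\cL|\geq|S|^r/2$. Then there are $\bx_1,\ldots,\bx_L\in\R^r$ and $C'\subset C$ such that $\nu(C')\geq(2K^r)^{-L}$ and $c^{-a}\bx_a\in\cL$ for all $c\in C'$ and $1\leq a\leq L$.
\end{lemma}
\begin{proof}
Choose the $\bx_a$ independently and uniformly in $(SC^{(a)})^r$. For each $c\in C$, the probability that $\bx_a\in c^a\cL$ for all $a$ is at least $(2K^r)^{-L}$. Now average over $c$.
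\end{proof}

We also need an asymmetric Balog--Szemer\'edi--Gowers lemma. The usual one \cite[Theorem 2.35]{TV} produces a set of small doubling, at an exponential cost. We ask for less, and the path argument of \cite{SSV} then gives polynomial bounds.

\begin{lemma}\label{lem.BSG}
Let $0<\beta<1$, let $k\geq(60/\beta)^3$, and let $\de$ be small. Let $\lambda$ be a probability measure on an abelian group with $|(\spt\lambda)^{[k]}|\leq\de^{-2}$, and suppose that $\lambda^{*k}(\Sigma)\geq\de^{\beta/10}$. Then there are $E\subset\spt\lambda$ and a finite non-empty $X\subset\Sigma$ with $\lambda(E)\geq\de^\beta$ and $|X+E|\leq\de^{-\beta}|X|$.
\end{lemma}
\begin{proof}
Let $Y_1,\ldots,Y_k$ be independent with law $\lambda$. For an interval $I\subset\{1,\ldots,k\}$, let $Y_I=\sum_{i\in I}Y_i$ have law $p_I$. With probability at least $1-k^2\de$, we have $p_I(Y_I)\geq\de^3$ for all $I$. By dyadic pigeonholing there are exponents $e(I)\in[0,3]$ and an event $\Omega$, of probability $\pi\geq\de^{\beta/10+o(1)}$, on which $Y_1+\cdots+Y_k\in\Sigma$ and
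\[
Y_I\in\Sigma_I:=\{x:\de^{e(I)}/2<p_I(x)\leq\de^{e(I)}\}\quad\text{for all }I.
\]
Note that $|\Sigma_I|\leq2\de^{-e(I)}$. If $I\subset I'$, then conditioning on the variables in $I'\setminus I$ gives $\pi\leq\de^{e(I)}|\Sigma_{I'}|$. Hence $e(I)\leq e(I')+\beta/10+o(1)$.

Let $J=\lceil40/\beta\rceil$, so that $k\geq2J^3$. We choose adjacent intervals $I_0<I_1<I_2<I_3$ from right to left, with $I_3$ ending at $k$ and $|I_0|=1$. For $i=3,2,1$, we may take $|I_i|\in\{J^{i-1},2J^{i-1},\ldots,J^i\}$ so that extending $I_i$ to the left by $J^{i-1}$ places raises its exponent by at most $3/J$. Since $|I_{i-1}|\leq J^{i-1}$,
\begin{equation}\label{eq.blocks}
e(I_{i-1}\cup I_i)\leq e(I_i)+3/J+\beta/10+o(1),\qquad i=1,2,3.
\end{equation}
Fix the variables outside these intervals so that $\Omega$ still has probability at least $\pi$. Put $y_i=Y_{I_i}$, and let $\mathcal G$ be the set of quadruples $(y_0,\ldots,y_3)$ which occur on $\Omega$. Their sums lie in one translate of $\Sigma$. Write $y_{i-1}\sim y_i$ if this pair appears in a member of $\mathcal G$. Let $y_1',y_2'$ be independent copies of $y_1,y_2$, and put $\theta=\pi/6$.

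Call $(y_1,y_3)$ \emph{bad} if $\P_{y_2'}(y_1\sim y_2'\sim y_3)<\theta^2$. Delete from $\mathcal G$ the quadruples for which
\[
\P_{y_1'}\bigl(y_1'\sim y_2,\ (y_1',y_3)\text{ is bad}\bigr)\geq\theta\quad\text{or}\quad\P_{y_1'}(y_0\sim y_1'\sim y_2)\leq2\theta.
\]
The first condition removes probability at most $\theta$, by Markov's inequality, and the second at most $2\theta$. Fix $y_1,y_2$ so that the surviving pairs $(y_0,y_3)$ have probability at least $\pi/2$. Let $E$ be their projection to the coordinate $y_0$, and let $X$ be a fibre of this projection with probability at least $\pi/2$. Then $\lambda(E)\geq\pi/2$ and $|X|\geq\frac\pi2\de^{-e(I_3)}$, and a translate of $X$ lies in $\Sigma$.

Every $(y_0,y_3)\in E\times X$ satisfies $\P(y_0\sim y_1'\sim y_2'\sim y_3)\geq\theta^3$. There are thus at least $\theta^3\de^{-e(I_1)-e(I_2)}$ representations
\[
y_0+y_3=(y_0+y_1')-(y_1'+y_2')+(y_2'+y_3)
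\]
with terms in $\Sigma_{I_0\cup I_1}$, $\Sigma_{I_1\cup I_2}$ and $\Sigma_{I_2\cup I_3}$. By \eqref{eq.blocks},
\[
|X+E|\leq\de^{-7\beta/10-9/J-o(1)}|X|\leq\de^{-\beta}|X|.\qedhere
\]
\end{proof}

\subsection*{Entropy}
We use entropy at a small scale $t$. Random variables are rounded down to $t\Z$, after any dilation. We write $H(X)$ for Shannon entropy and $H^\circ(X)$ for the entropy of $\lfloor X/t^\eta\rfloor$. These, and all other information quantities, are divided by $\log(1/t)$. Rounding affects the entropy of a linear combination by $o(1)$. For independent copies of $X$ and $Y$, put
\[
\dd(Y;X)=H(X+Y)-H(X)=I(Y;X+Y)\geq0.
\]

\begin{lemma}\label{lem.entropy}
Let $U,U',V$ be independent.
\begin{enumerate}
\item[(a)] $\dd(V;U)\leq\dd(V;U')+\dd(U';U)$.
\item[(b)] $\dd(W+W';U+U')\leq\dd(W;U)+\dd(W';U')$, even if $W,W'$ are dependent.
\item[(c)] $H^\circ(U)\geq H^\circ(V)-\dd(V;U)-o(1)$.
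\item[(d)] Averaging over the value of $U+U'$,
\[
\dd(V;U+U')+\E\,\dd\bigl(V;(U\mid U+U')\bigr)\leq\dd(V;U)+\dd(V;U')+\dd(V;V).
\]
\item[(e)] Let $F,F'$ be arbitrary, let $Z=F+F'$, and let $F_z=(F\mid Z=z)$. Then
\[
\E_z\,\dd(F_z;F_z)\leq3I(F;F')+2H(Z)-H(F)-H(F').
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), data processing gives $\dd(V;U+U')\leq\dd(V;U')$, and $H(U+V)\leq H(U+U'+V)$. In (b), the left side is at most $I(W,W';U+W,U'+W')$, which is at most the right side. For (c), split $H(U+V)$ at scale $t^\eta$ to get $H(U+V)\geq H^\circ(V)+H(U)-H^\circ(U)-o(1)$. For (d), let $V'$ be an independent copy of $V$. Then
\begin{align*}
H(U+V)+H(U'+V')&\geq H(U+U'+V)+H(U+V\mid U+U',V+V')\\
&\geq H(U+U'+V)+H(U+V\mid U+U')-I(V;V+V').
\end{align*}
Subtract $H(U)+H(U')=H(U+U')+H(U\mid U+U')$. Part (e) is the entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT}, since the Ruzsa distance between $F_z$ and $z-F_z$ is $\dd(F_z;F_z)$.
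\end{proof}

\subsection*{Projections}
Our one deep input is the following consequence of the Furstenberg set theorem of Ren and Wang \cite{RW}.

\begin{theorem}[{\cite[Corollary 1.3]{OS}}]\label{thm.proj}
Let $0<s\leq1$, $0<a<1$, $0<u\leq2\min\{a,1-a\}$ and $0<\zeta<a+su/2$. There is $\chi>0$ such that the following holds for small dyadic $t$. Let $P$ consist of $t^{-2a}$ dyadic $t$-squares in $[0,1]^2$, with at most $t^u|P|$ in any square of side $t^{1-a}$. If $\Theta\subset S^1$ is a $(t,s,t^{-\chi})$-set, then the orthogonal projection of $P$ in some direction of $\Theta$ has $t$-covering number at least $t^{-\zeta}$.
\end{theorem}

We need an entropy version in which every exponent is explicit. The passage from a random variable to a set follows \cite{GMT}.

\begin{lemma}\label{lem.growth}
Let $0<\gamma\leq\eta$, let $\beta=(\ka\gamma/1000)^2$, and let $t$ be small. Let $U$ take values in $[0,1]$, with $H(U)\leq1-2\eta$ and $H^\circ(U)\geq\gamma$. Let $\nu$ be a finitely supported $(t^2,\ka,t^{-\beta})$-measure on $[1,2]$ with $1\in\spt\nu$. Then $\dd(zU;U)>\beta$ for some $z\in\spt\nu$.
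\end{lemma}
\begin{proof}
Suppose not. Let $U'$ be an independent copy of $U$, and let $E$ be the set of $u\in\spt U$ for which the relative entropy $D(U+u\,\|\,U+U')$ is at most $\sqrt\beta$. The mean of this relative entropy is $\dd(U;U)\leq\beta$, so $\P(U\notin E)\leq\sqrt\beta$. Consequently
\[
|E|\geq t^{-H(U)+2\sqrt\beta},\qquad N_{t^\eta}(E)\geq t^{-\gamma+2\sqrt\beta}.
\]
Any $E$-valued $W$ has $\dd(W;U)\leq\E\,D(U+W\,\|\,U+U')\leq\sqrt\beta$, where the expectation is over the value of $W$. By Lemma \ref{lem.entropy}(a), also $\dd(zW;U)\leq\sqrt\beta+\beta+o(1)$ for $z\in\spt\nu$. Choose $(W,W')\in E^2$ so that $W+zW'$ is uniform on a maximal $t$-separated subset of $E+zE$. Lemma \ref{lem.entropy}(b) gives $h_t(E+zE)\leq H(U)+3\sqrt\beta$. Hence $|E|\leq t^{-1+\eta}$ and
\begin{equation}\label{eq.smallE}
N_t(E+zE)\leq t^{-5\sqrt\beta}|E|\qquad(z\in\spt\nu).
\end{equation}
If $I$ is an interval of length $t^\eta$, then $N_{t^\eta}(E)|E\cap I|\lesssim N_t(E+E)$, so $|E\cap I|\leq t^{\gamma/2}|E|$.

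Choose a closed interval $J=[z_0,z_1]$, of length $\rho\in[t^2,1]$, which maximises $\nu(J)\rho^{-\ka/2}$. Then $\rho^{\ka/2}\leq\nu(J)\leq t^{-\beta}\rho^\ka$, so $\rho\geq t^{2\beta/\ka}>t$. By maximality $z_0,z_1\in\spt\nu$, and the map $z\mapsto w=(z-z_0)/\rho$ sends the normalised restriction of $\nu$ to $J$ to a $(t,\ka/2,2)$-measure. By dyadic pigeonholing, the support of the latter contains a $(t,\ka/2,t^{-o(1)})$-set.

Let $a$ be the largest multiple of $\beta$ below $h_t(E)$; there are boundedly many possible values. Apply Theorem \ref{thm.proj} to a subset of $E\times E$ of size $t^{-2a}$, with $s=\ka/2$ and $u=\gamma/2$. We obtain $z\in\spt\nu$ such that $N_t(E+wE)\geq t^{-\ka\gamma/16}|E|$. However,
\[
\rho(E+wE)\subset z_1E-z_0E+zE-z_0E.
\]
So \eqref{eq.signs} and \eqref{eq.smallE} give $N_t(E+wE)\lesssim t^{-40\sqrt\beta-2\beta/\ka}|E|$, a contradiction.
\end{proof}

\subsection*{Short polynomials}
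Write $\|Q\|$ for the sum of the absolute values of the coefficients of a polynomial $Q$. This norm is submultiplicative.

\begin{lemma}\label{lem.poly}
There is an absolute constant $M_1$ with the following property. For each $m\geq2$ there is an integer $c_m\neq0$ such that, for every integer $0\leq N\leq2^m$, some $Q_{m,N}\in\Z[z]$ of degree and norm at most $m^{M_1}$ satisfies
\[
Q_{m,N}(z)\equiv Nc_m(z-1)^m\pmod{(z-1)^{m+1}}.
\]
\end{lemma}
\begin{proof}
Put $k=3(m+1)$, and let $\mathcal T(P)\in\R^k$ list the Taylor coefficients of $P$ at $1$ of orders $0,\ldots,k-1$. On the $2^{k^4}$ polynomials of degree less than $k^4$ with coefficients in $\{0,1\}$, the map $\mathcal T$ takes at most $k^{5k^2}<2^{k^4}$ values. So there is $R_0\neq0$, of degree less than $k^4$ and with coefficients in $\{0,\pm1\}$, such that $\mathcal T(R_0)=0$.

The order of $R_0$ at $1$ may be much larger than $k$, and we next correct this. Consider the real polynomials
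\[
P(z)=\sum_{i<k}p_i\Bigl(\frac{z^{k^{20}}-1}2\Bigr)^i,\qquad p_i\in[0,1].
\]
The map $(p_i)\mapsto\mathcal T(P)$ is triangular, and its image has volume at least $k^{19k(k-1)/2}$. Write $P=P_0+R_0F$ with $\deg P_0<k^4$, and round the coefficients of $P_0$ and $F$ to the nearest integers. This gives $\widetilde P\in\Z[z]$ with $\deg\widetilde P<k^{21}$ and $\|\widetilde P\|\leq k^{25}$. Only the rounding of $P_0$ affects $\mathcal T$, so $\mathcal T(P)-\mathcal T(\widetilde P)$ lies in a fixed box with sides $k^{4(i+1)}$, $0\leq i<k$. Comparing volumes, $\mathcal T(\widetilde P)$ takes at least $k^{k(15k-23)/2}\geq k^{36(m+1)^2}$ values. Its first $m+1$ coordinates are integers bounded by $k^{25+21m}$, so together they take at most $k^{26(m+1)^2}$ values. A difference of two polynomials $\widetilde P$ therefore has the form
\[
R=(z-1)^{m+j}R_1,\qquad R_1\in\Z[z],\quad R_1(1)\neq0,\quad1\leq j\leq3m.
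\]
The degree and norm of $R$ are at most $\Lambda=k^{26}$. Each division by $z-1$ multiplies the norm by at most $\Lambda$, so $\|R_1\|\leq\Lambda^{5m}$. Set $c_m=R_1(1)$.

Finally, let $T=32\Lambda^5$ and $\Phi=T^{-m}(1+z+\cdots+z^{T-1})^m$. Since $\Phi(1)=1$, there is a real polynomial $F_1$ with
\[
F_0:=N\bigl(1-(1-\Phi)^j\bigr)=N\Phi\sum_{i<j}(1-\Phi)^i=N+(z-1)^jF_1.
\]
We have $\|(z-1)^mF_0\|\leq2^m(2/T)^m2^{3m}=\Lambda^{-5m}$. Round $F_1$ to $\widetilde F_1\in\Z[z]$, and put
\[
Q_{m,N}=(z-1)^mR_1\bigl(N+(z-1)^j\widetilde F_1\bigr)=(z-1)^mR_1F_0+R(\widetilde F_1-F_1).
\]
The first expression gives the congruence. The second shows that the degree and norm are at most $\Lambda(1+jmT)$.
\end{proof}

\section{Sums of dilates}
In this section $\mu$ and $\nu$ are probability measures with finite supports $B\subset[-1,1]$ and $C\subset[1,2]$. The set $S\subset[1,\Lambda]$ is finite and non-empty, and $s,s_1,s_2,\ldots$ are independent and uniform in $S$. The constant $\Lambda$ affects only how small the scale must be. We first allow exponentially large integer coefficients.

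\begin{proposition}\label{prop.window}
There are polynomial integers $\ell,k,q$ and a polynomial $\omega>0$ such that the following holds for small $t$. Suppose that $\mu,\nu$ are $(t^2,\ka,t^{-\omega})$-measures and $|SC|\leq t^{-\omega}|S|$. Then there are integers $0\leq N_1,\ldots,N_k\leq2^\ell$ such that $G=N_1B+\cdots+N_kB$ satisfies
\[
\E\,h_t(s_1G+\cdots+s_qG)\geq1-4\eta.
\]
\end{proposition}
\begin{proof}
\step{1}{Choice of constants}
Put $\gamma=\ka\eta/2$, and let $\beta$ be given by Lemma \ref{lem.growth} with $\gamma/40$ in place of $\gamma$. Set
\begin{gather*}
\rho_0=\gamma/120,\qquad\alpha_2=(\beta\rho_0/10)^2,\qquad\alpha_1=(\alpha_2\rho_0/20)^2,\qquad p=\lceil4/\alpha_1\rceil,\\
\ell=\lceil200/(\gamma\alpha_1)\rceil,\qquad k=\lceil2\ell^2/\gamma\rceil,\qquad q=\lceil2/(\eta\rho_0)\rceil,\qquad\omega=\beta/(2p+2).
\end{gather*}

\step{2}{A random variable with small doubling}
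We find integers $N_j$ and a random variable $V$, taking values within $O(t)$ of $G$, such that
\begin{equation}\label{eq.V}
H^\circ(V)\geq\gamma/20,\qquad\dd(V;V)\leq\alpha_1/2.
\end{equation}
Let $Y_1,\ldots,Y_k$ be independent with law $\mu$, rounded to $t\Z$. Then $H^\circ(Y_j)\geq\gamma$. A \emph{form of level $l$} is $\sum_jN_jY_j$, where $(N_j)$ is a sum of $2^l$ independent uniform vectors in $\{0,1\}^k$. Different forms have independent coefficients. All entropies in this step are conditioned on the coefficients.

Let $\mathcal K_i$ consist of $i$ forms of each of the levels $0,\ldots,\ell-1$. Let $\phi_i(l)\in[0,1+o(1)]$ be the entropy of a new form of level $l$, given $\mathcal K_i$. If $F,F'$ are two new forms of level $l$, then $Z=F+F'$ is a form of level $l+1$. Hence
\begin{align*}
I(F;F'\mid\mathcal K_i)&\leq\phi_i(l)-\phi_{i+1}(l),\\
H(Z\mid\mathcal K_i)-H(F\mid\mathcal K_i)&=\phi_i(l+1)-\phi_i(l).
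\end{align*}
Choose $i,l$ independently and uniformly in $\{0,\ldots,\ell-1\}$. By telescoping, both quantities have mean at most $1/\ell+o(1)$. Their sum is $I(F;Z\mid\mathcal K_i)$.

Since $H(\mathcal K_i)\leq\ell^2$, we have $H^\circ(Y_1,\ldots,Y_k\mid\mathcal K_i)\geq k\gamma/2$ for every choice of coefficients. The coefficient vector of a form is uniform modulo $2$, so $2k$ new forms of level $l$ have full rank with probability at least $1/2$. When they do, their values at scale $t^\eta$ determine the $Y_j$ at that scale, up to $O(1)$ choices. Thus $2k\,H^\circ(F\mid\mathcal K_i)\geq k\gamma/4-o(1)$.

Let $V$ be $F$ conditioned on $i$, $l$, all coefficients, and the values of $\mathcal K_i$ and $Z$. The above estimates and Lemma \ref{lem.entropy}(e) give
\[
\E\,H^\circ(V)\geq\gamma/8-2/\ell-o(1),\qquad\E\,\dd(V;V)\leq5/\ell+o(1).
\]
Some outcome therefore has $H^\circ(V)-\frac{\gamma\ell}{100}\dd(V;V)\geq\gamma/20$. As $H^\circ(V)\leq1$, this implies \eqref{eq.V}. We take the $N_j$ to be the coefficients of $F$ in this outcome.

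\step{3}{Near-minimisers of a functional}
For a probability measure $\lambda$ on $[1,2\Lambda]$ and $\rho\in\R$, define
\[
\Psi_{\lambda,\rho}(U)=\int\dd(xV;U)\,d\lambda(x)+\rho H(U),\qquad\psi_\lambda(\rho)=\inf_U\Psi_{\lambda,\rho}(U),
\]
where the infimum is over $[0,1]$-valued $U$. The function $\psi_\lambda$ is concave, with slopes in $[0,1+o(1)]$. For $|\rho|\leq1$, every bounded $U$ satisfies $\Psi_{\lambda,\rho}(U)\geq\psi_\lambda(\rho)-o(1)$, as we see by conditioning on its integer part. A $[0,1]$-valued $U$ is an \emph{$\alpha$-minimiser} for $\lambda$ if $\Psi_{\lambda,\rho}(U)\leq\psi_\lambda(\rho)+\alpha$. Put
\[
D_\lambda(\rho,\alpha)=\frac{2\psi_\lambda(\rho)-\psi_\lambda(\rho-\sqrt\alpha)-\psi_\lambda(\rho+\sqrt\alpha)}{\sqrt\alpha}+4\sqrt\alpha\geq0.
\]

\begin{claim}\label{claim.close}
Let $\alpha\in\{\alpha_1,\alpha_2\}$. For $\rho\in[\rho_0,2\rho_0]$, any two $\alpha$-minimisers $U,U'$ satisfy $\dd(U';U)\leq D_\lambda(\rho,\alpha)+o(1)$. The mean of $D_\lambda(\rho,\alpha)$ over $\rho\in[\rho_0,2\rho_0]$ is at most $2\sqrt\alpha/\rho_0$.
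\end{claim}
\begin{proof}
Take $U,U'$ independent, and drop the subscripts. By Lemma \ref{lem.entropy}(d) and \eqref{eq.V},
\[
\Psi(U+U')+\E\,\Psi(U\mid U+U')\leq\Psi(U)+\Psi(U')+\alpha.
\]
The second term is at least $\psi(\rho)$, so $\Psi(U+U')\leq\psi(\rho)+3\alpha$. Therefore
\begin{align*}
\psi(\rho-\sqrt\alpha)&\leq\psi(\rho)+3\alpha-\sqrt\alpha H(U+U')+o(1),\\
\psi(\rho+\sqrt\alpha)&\leq\psi(\rho)+\alpha+\sqrt\alpha H(U).
\end{align*}
Adding these proves the first assertion. The numerator in $D_\lambda$ is non-negative, and its integral over $\R$ is $\alpha$ times the total variation of $\psi'$. This proves the second.
\end{proof}

We identify $S$, or a tuple, with its uniform measure. Let $\bs=(s_1,\ldots,s_p)$. By Markov's inequality we may fix $\rho\in[\rho_0,2\rho_0]$ with
\begin{equation}\label{eq.rho}
\E\,D_\bs(\rho,\alpha_1)\leq5\sqrt{\alpha_1}/\rho_0=\alpha_2/4,\qquad D_S(\rho,\alpha_2)\leq5\sqrt{\alpha_2}/\rho_0=\beta/2.
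\end{equation}
From now on we omit $\rho$ from the notation.

\step{4}{A small sample determines the minimiser}
Let $\cL$ be the set of $\bs\in S^p$ such that every $(1/p)$-minimiser for $\bs$ is an $\alpha_2$-minimiser for $S$. We show that $|\cL|\geq|S|^p/2$.

Choose a $(1/p)$-minimiser $U_\bs$ for each $\bs$, independently of the order of its coordinates. If $\bs\notin\cL$, choose one which is not an $\alpha_2$-minimiser for $S$. Obtain $\bs'$ from $\bs$ by resampling $s_1$. Since $|\Psi_\bs-\Psi_{\bs'}|\leq1/p+o(1)$, both $U_\bs$ and $U_{\bs'}$ are $\alpha_1$-minimisers for $\bs$. By Claim \ref{claim.close} and Lemma \ref{lem.entropy}(a),
\[
\dd(s_1V;U_{\bs'})\leq\dd(s_1V;U_\bs)+D_\bs(\alpha_1)+o(1).
\]
Take expectations. On the left $s_1$ is independent of $\bs'$, and on the right it may be replaced by any $s_j$. As $\bs$ and $\bs'$ have the same law and $\E\,\psi_\bs\leq\psi_S$, we obtain
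\[
\E\,\Psi_S(U_{\bs'})\leq\E\,\Psi_\bs(U_\bs)+\alpha_2/4+o(1)\leq\psi_S+\alpha_2/2.
\]
Markov's inequality now gives the bound on $|\cL|$.

\step{5}{Applying the projection theorem}
Lemma \ref{lem.CS}, with $L=1$, gives $\bx$ and $C'\subset C$ such that $\nu(C')\geq t^{p\omega}/2$ and $\bx/c\in\cL$ for $c\in C'$. Let $U$ be a $(1/2p)$-minimiser for $\bx$. For $c\in C'$, dilation shows that $U/c$ is a $(1/p)$-minimiser for $\bx/c$. It is therefore an $\alpha_2$-minimiser for $S$. Put $c_0=\min C'$ and $U_0=U/c_0$. By Claim \ref{claim.close} and \eqref{eq.rho}, each $z=c/c_0\in C'/c_0$ satisfies
\begin{equation}\label{eq.invariant}
\dd(zU_0;U_0)=\dd(U/c_0;U/c)+o(1)\leq\beta.
\end{equation}
Moreover, $C'/c_0\subset[1,2]$ contains $1$ and is the support of a $(t^2,\ka,t^{-\beta})$-measure.

Suppose that the proposition fails for our $G$. Let $X_j=s_1V_1+\cdots+s_jV_j$, where the $V_i$ are independent copies of $V$ and the $s_i$ are regarded as fixed in computing entropies. Then $\E\,H(X_j)\leq1-4\eta+o(1)$ for $j\leq q$. Averaging $\Psi_S(X_j)$ over the $s_i$ and over $0\leq j<q$, and telescoping, gives $\psi_S\leq1/q+\rho(1-4\eta)+o(1)$. Since $1/q+\alpha_2\leq\eta\rho_0$, we get
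\[
\Psi_S(U_0)\leq\rho(1-2\eta).
\]
So $H(U_0)\leq1-2\eta$, and $\dd(sV;U_0)\leq2\rho_0$ for some $s\in S$. By Lemma \ref{lem.entropy}(c) and \eqref{eq.V}, $H^\circ(U_0)\geq\gamma/40$. Now \eqref{eq.invariant} contradicts Lemma \ref{lem.growth}.
\end{proof}

We now remove the large coefficients.

\begin{proposition}\label{prop.core}
There are polynomial integers $L,R$ and a polynomial $\e>0$ such that the following holds for small $\de$. If $\mu,\nu$ are $(\de,\ka,\de^{-\e})$-measures and $|SC^{(L)}|\leq\de^{-\e}|S|$, then
\[
\E\,h(s_1B+\cdots+s_RB)\geq1-\ka/4.
\]
\end{proposition}
\begin{proof}
\step{1}{Choice of constants}
Take $\ell,k,q,\omega$ from Proposition \ref{prop.window}, and set
\begin{gather*}
\theta=\frac{\ka\eta}{10\ell},\qquad L=\lceil\theta^{-M_1}\rceil,\qquad r_0=\Bigl\lceil\frac{16qkL}{\theta\eta}\Bigr\rceil,\\
J=\lceil8r_0/\ka\rceil,\qquad R=r_0J,\qquad\e=\min\{\omega\theta,\theta/(4r_0L)\}.
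\end{gather*}
Let $\phi(j)=\E\,h(s_1B+\cdots+s_jB)$, a non-decreasing function with $\phi(0)=0$. Suppose that $\phi(R)<1-\ka/4$.

\step{2}{Finding a geometric progression of good dilates}
Choose $1\leq r\leq r_0$ with $\phi(r+1)-\phi(r)\leq1/r_0$, and then $0\leq j<J$ with $\phi(jr+r)-\phi(jr)\leq1/J$. For $\bs\in S^r$, put $V(\bs)=s_1B+\cdots+s_rB$. By averaging, some sum $X$ of $jr$ dilates of $B$ satisfies
\[
h(X)+\frac{\ka J}8\,\E_\bs\,\gr(V(\bs);X)\leq1-\ka/8.
\]
Thus $h(X)\leq1-\ka/8$ and $\E_\bs\,\gr(V(\bs);X)\leq1/r_0$. By Markov's inequality, the set
\[
\cL=\bigl\{\bs\in S^r:\E_s\,\gr(sB;V(\bs))+\gr(V(\bs);X)\leq4/r_0\bigr\}
\]
contains at least half of $S^r$. Let $\bx_a$ and $C'$ be given by Lemma \ref{lem.CS}, so that $\nu(C')\geq\de^{\theta/2}$. Some interval of length $\de^\theta$ meets $C'$ in measure $\gtrsim\de^{3\theta/2}$, whereas balls of radius $\de^{3\theta/\ka}$ have measure at most $\de^{2\theta}$. So there are $c,c'\in C'$ such that $z=c/c'$ satisfies
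\[
\de^{3\theta/\ka}/2\leq t:=|z-1|\leq\de^\theta.
\]
For each $0\leq a\leq L$ there is $\bs\in\cL$ with $z^a\bs\in\cL$: for $a\geq1$, take $\bs=c^{-a}\bx_a$. Applying \eqref{eq.trans} with $F=z^aV(\bs)=V(z^a\bs)$ gives
\begin{equation}\label{eq.GP}
\E_s\,\gr(z^asB;X)\leq8/r_0+o(1),\qquad0\leq a\leq L.
\end{equation}

\step{3}{Filling almost every scale}
Proposition \ref{prop.window} applies at scale $t$; let $N_i$ and $G$ be as there. Put $D=\lfloor\log\de/\log t\rfloor\leq1/\theta$. For $\ell\leq m<D$, use Lemma \ref{lem.poly} to define the random sets
\[
G_m=\sum_{j=1}^q\sum_{i=1}^kQ_{m,N_i}(z)\,s_jB,\qquad W=G_\ell+\cdots+G_{D-1}.
\]
The set $G_m$ is within Hausdorff distance $O(t^{m+1})$ of
\[
c_m(z-1)^m(s_1G+\cdots+s_qG).
\]
Its diameter is thus at most $\Gamma t^m$ for a constant $\Gamma$. It also contains $\gtrsim N_t(s_1G+\cdots+s_qG)$ points which are $(2\Gamma+1)t^{m+1}$-separated. The sums formed by taking one such point for each $m$ are distinct and $t^D$-separated, and $t^D\geq\de$. Hence
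\[
\E\,h(W)\geq(D-\ell)\frac{\log t}{\log\de}(1-4\eta)-o(1)\geq1-5\eta,
\]
where we used $(\ell+1)\log t/\log\de\leq\eta$.

On the other hand, expand each polynomial into at most $L$ signed monomials. This places $W$ inside a signed sum of at most $qkL/\theta$ sets $z^as_jB$ with $0\leq a\leq L$. The list of pairs $(a,j)$ does not depend on $s_1,\ldots,s_q$. By \eqref{eq.signs} and \eqref{eq.GP},
\[
\E\,h(W)\leq h(X)+\frac{16qkL}{\theta r_0}+o(1)\leq1-\ka/8+\eta+o(1).
\]
Since $6\eta<\ka/8$, this is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm.fourier}}
\step{1}{Choice of constants}
Take $L,R,\e$ from Proposition \ref{prop.core}, and set
\begin{gather*}
\alpha=\ka/(10R),\qquad r_0=\lceil3/\alpha\rceil,\qquad\beta_2=\e/(2L),\\
\beta_1=\min\{\beta_2/20,\ \e/(2r_0),\ \alpha/(2r_0)\},\qquad k=\lceil(60/\beta_1)^3\rceil.
\end{gather*}
These are polynomial, so we may choose $M$ with $\tau\leq\beta_1/(20k)$ and $n-1\geq(60/\beta_2)^3$. Suppose that the conclusion fails. Let $\mu$ be the law of the difference of two independent samples from $\mu_0$, and let $\nu=\frac1n(\mu_1+\cdots+\mu_n)$. Put $\varpi=\nu^{\boxtimes(n-1)}$ and $\lambda=\mu\boxtimes\varpi$. Then $\widehat\lambda\geq0$, and positivity gives $\int\widehat\lambda(\xi x)\,d\nu(x)\geq n^{-n}\de^\tau$.

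\step{2}{From Fourier bias to a small sumset}
By Jensen's inequality and Fubini's theorem,
\[
\int\widehat\nu(\xi w)\,d\lambda^{*k}(w)=\int\widehat\lambda(\xi x)^k\,d\nu(x)\gtrsim\de^{k\tau}.
\]
So $\Sigma=\{|w|\leq k2^n:|\widehat\nu(\xi w)|\geq\de^{2k\tau}\}$ has $\lambda^{*k}(\Sigma)\geq\de^{2k\tau}\geq\de^{\beta_1/10}$. The function $\widehat\nu$ is $O(1)$-Lipschitz, so Plancherel's theorem and non-concentration give
\[
\cn\Sigma\lesssim\de^{-6k\tau}\int_{|\zeta|\lesssim1/\de}|\widehat\nu(\zeta)|^2\,d\zeta\lesssim\de^{-7k\tau-1+\ka}.
\]

We now discretise. Round $\mu$ towards zero to $\de\Z$, round $\nu$ down to the group $\exp(\de\Z)$, and redefine $\varpi$ accordingly. Both $\mu$ and $\nu$ are now $(\de,\ka,\de^{-2\tau})$-measures. Write $[w]$ for the rounding of $w$ to $\de\Z$, and replace $\lambda$ by the law of $[sy]$ under $\varpi\times\mu$. Replace $\Sigma$ by the points of $\de\Z$ in a suitable $O(\de)$-neighbourhood of it. We still have $\lambda^{*k}(\Sigma)\geq\de^{\beta_1/10}$, and $h(\Sigma)\leq1-\ka/2$. Lemma \ref{lem.BSG} and \eqref{eq.PR} give $E\subset\de\Z$ and a non-empty $X\subset\Sigma$ with
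\begin{equation}\label{eq.E}
\lambda(E)\geq\de^{\beta_1},\qquad\gr(E^{[r]};X)\leq\alpha/2+o(1)\quad(1\leq r\leq r_0).
\end{equation}

\step{3}{Finding one set with many good dilates}
Let $B_0$ be the set of $y\in\spt\mu$ with $\varpi\{s:[sy]\in E\}\geq\de^{\beta_1}/2$. Then $\mu(B_0)\geq\de^{\beta_1}/2$. Call $B'\subset B$ \emph{dense} in $B$ if $\mu(B')\geq\de^{\beta_1}\mu(B)/4$.

Start with $(B,r)=(B_0,r_0)$. Whenever some $B'$ dense in $B$ has $h(B'^{[r-1]})<h(B^{[r]})-\alpha$, replace $(B,r)$ by $(B',r-1)$. This happens at most $2/\alpha$ times. At the end $r\geq2$ and $\mu(B)\gtrsim\de^{r_0\beta_1}\geq\de^{\e/2}$. Since $B'^{[r-1]}+B\subset B^{[r]}$, we also have
\begin{equation}\label{eq.dense}
\gr(B;B'^{[r-1]})\leq\alpha\quad\text{for every $B'$ dense in $B$}.
\end{equation}
Let $S_1$ be the set of $s\in\spt\varpi$ for which $B_s=\{y\in B:[sy]\in E\}$ is dense in $B$. As $B\subset B_0$, the $\varpi$-mean of $\mu(B_s)/\mu(B)$ is at least $\de^{\beta_1}/2$. Hence $\varpi(S_1)\geq\de^{\beta_1}/4\geq\de^{\beta_2/10}$. The set $sB_s^{[r-1]}$ lies within $O(\de)$ of $E^{[r-1]}$. So \eqref{eq.trans}, \eqref{eq.E} and \eqref{eq.dense} give
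\begin{equation}\label{eq.good}
\gr(sB;X)\leq2\alpha\qquad(s\in S_1).
\end{equation}

\step{4}{Conclusion}
Apply Lemma \ref{lem.BSG} to $\nu$ and $S_1$ in the multiplicative group $\exp(\de\Z)$, with $\beta_2$ and $n-1$ in place of $\beta$ and $k$. Then apply \eqref{eq.PR}. We obtain $C\subset\spt\nu$ and a non-empty $S\subset S_1\subset[1,2^n]$ with $\nu(C)\geq\de^{\beta_2}$ and $|SC^{(L)}|\leq\de^{-\e}|S|$. The normalised restrictions of $\mu$ to $B$ and of $\nu$ to $C$ are $(\de,\ka,\de^{-\e})$-measures. By Proposition \ref{prop.core}, there are $s_1,\ldots,s_R\in S$ with $h(s_1B+\cdots+s_RB)\geq1-\ka/4$. But \eqref{eq.PR} and \eqref{eq.good} bound this quantity by
\[
h(X)+2R\alpha+o(1)\leq1-3\ka/10+o(1).
\]
This contradiction proves the theorem.\qed

\section{Proof of Theorem \ref{thm.main}}
Take polynomial $\tau$ and $n$ from Theorem \ref{thm.fourier}, and put $r=\lceil2/\tau\rceil$. Let $\mu,\nu$ be the uniform measures on $B,C$. These are $(\de,\ka,O(K))$-measures. Let $s,s_1,\ldots,s_r$ be independent with law $\nu^{\boxtimes n}$, and put $W=s_1B+\cdots+s_rB$.

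\step{1}{The set $W$ is usually large}
There is $\xi_0\lesssim K^{1/\tau}$ such that Theorem \ref{thm.fourier} applies at scale $1/|\xi|$ whenever $\xi_0\leq|\xi|\leq1/\de$. For such $\xi$ it gives $\E|\widehat\mu(\xi s)|^2\leq|\xi|^{-\tau}$. Any probability measure $\lambda$ on $W$ satisfies $\int_{|\xi|\leq1/\de}|\widehat\lambda|^2\gtrsim1/(\de\cn W)$, by Plancherel's theorem with the Fej\'er kernel and Cauchy--Schwarz. Therefore
\begin{equation}\label{eq.large}
\E\,\frac1{\de\cn W}\lesssim\int_{|\xi|\leq1/\de}\bigl(\E|\widehat\mu(\xi s)|^2\bigr)^r\,d\xi\lesssim K^{1/\tau}.
\end{equation}

\step{2}{The set $W$ is often small}
Assume that $\cn{A+B}+\cn{AC}\leq K|A|$. After taking logarithms, \eqref{eq.PR} gives $A'\subset A$ with $|A'|\gtrsim|A|$ and $\cn{A'C^{(n)}}\lesssim K^n|A|$. Let $F$ be the $\de$-neighbourhood of $A'$. The function $f(x)=\P(x\in sF)$ has integral $\gtrsim\de|A|$, and its support has measure $\lesssim K^n\de|A|$. By H\"older's inequality, $F^*=s_1F\cap\cdots\cap s_rF$ satisfies
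\[
\E\,\mathrm{Leb}(F^*)=\int f^r\gtrsim K^{-nr}\de|A|.
\]
We always have $\cn{F^*}\lesssim|A|$. So, with probability $\gtrsim K^{-nr}$, we have $\cn{F^*}\gtrsim K^{-nr}|A|$. On this event, for every $j$,
\[
\cn{F^*+s_jB}\leq\cn{s_j(F+B)}\lesssim K|A|\lesssim K^{nr+1}\cn{F^*}.
\]
Then \eqref{eq.PR} gives $\cn W\lesssim K^{r(nr+1)}|A|$. Comparing with \eqref{eq.large},
\[
\de|A|\gtrsim K^{-1/\tau-nr-r(nr+1)}.
\]
The exponent is polynomial, which proves the first assertion. Taking $K=\de^{-\e}$ gives the second.\qed

\section{Proof of Theorem \ref{thm.example}}
In this section the constants in $O(\,\cdot\,)$ are absolute, while $\lesssim$ may depend on $\ka$ and $\sg$.

\step{1}{Number fields}
Let $\mathcal O\subset\R$ be the ring of integers of a totally real field of degree $n$. Let $P(X)$ be the set of elements of $\mathcal O$ whose conjugates all have modulus at most $X$. Let $G(Y)$ be the set of units whose conjugates all have modulus in $[e^{-Y},e^Y]$. By Martinet's theorem and the lattice point counts in \cite[Section 3]{BSSZ}, there are an absolute constant $\Gamma$ and fields of arbitrarily large degree such that, for $X,Y\geq1$,
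\[
(X/\Gamma)^n\leq|P(X)|\leq(3X)^n,\qquad(\sqrt Y/\Gamma)^n\leq|G(Y)|\leq(\Gamma Y)^n.
\]
Fix an absolute $Y\geq2$ with $|P(Y)|,|G(Y)|\geq e^n$. Taking norms shows that non-zero elements of $P(X)$ have modulus at least $X^{-n}$. Put
\[
J=\lfloor1/(10Y\ka)\rfloor,\qquad d=\lfloor J/\log J\rfloor,\qquad t=e^{-n/\ka},\qquad\de=t^d.
\]
Here $J$ is large because $\ka$ is small, and we let $n\to\infty$.

\step{2}{A construction in $\mathcal O[T]/(T^d)$}
Let $X_i=e^{2YJ}J^{3i}$ and $w=1+J^{-2}$. With all indices less than $d$, define
\begin{gather*}
\mathcal B=\Bigl\{\sum_{i\geq0}a_iT^i:a_i\in P(Y)\Bigr\},\qquad
\mathcal P(\lambda)=\Bigl\{\sum_{i\geq0}x_iT^i:x_i\in P(\lambda X_i)\Bigr\},\\
\mathcal C=\Bigl\{u\Bigl(1+\sum_{i\geq1}a_iT^i\Bigr):u\in G(Y),\ a_i\in P(Y)\Bigr\}.
\end{gather*}
Since $w^{J^2}\leq e$, we have $|\mathcal P(w^{J^2})|\leq e^{O(nd)}|\mathcal P(1)|$. As $d\leq J$, some $\lambda\in\{1,w^J,\ldots,w^{J(J-1)}\}$ has $|\mathcal P(\lambda w^J)|\leq e^{O(n)}|\mathcal P(\lambda)|$. Put
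\[
\mathcal A_j=G(jY)\,\mathcal P(\lambda w^j),\qquad0\leq j\leq J.
\]
The inequalities $Ye^{YJ}\leq J^{-2}X_0$ and $Y\sum_{i'<i}X_{i'}\leq J^{-2}X_i$ show, respectively, that
\[
\mathcal A_j+\mathcal B\subset\mathcal A_{j+1},\qquad\mathcal A_j\mathcal C\subset\mathcal A_{j+1}\qquad(0\leq j<J).
\]
Also $|\mathcal A_J|\leq J^{O(n)}|\mathcal A_0|$. We may therefore fix $j\leq J-2$ with
\[
|\mathcal A_{j+2}|\leq K|\mathcal A_j|,\qquad K=\exp\bigl(O(nJ^{-1}\log J)\bigr).
\]
Since $\log(1/\de)=nd/\ka$, we have $K\leq\de^{-O(\ka^3\log^2(1/\ka))}$.

\step{3}{Passing to the real line}
Let $\pi$ evaluate representatives of degree less than $d$ at $T=t$. On our sets it is additive, and multiplicative up to an error $\lesssim\de$. The coefficients of elements of $\mathcal A_J$ lie in $P(X)$ with $X=e^{5YJ}/3$, and $(3X)^n\leq t^{-1/2}$. Hence $|\mathcal A_J|\leq\de^{-1/2}$. The images of two elements which first differ in the coefficient of $T^i$ are at distance at least $t^{i+1/2}/2$, which is much larger than $\de$.

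For $\mathcal B$ and $\mathcal C$ this distance is at least $t^ie^{-O(n)}$, since their coefficients lie in $P(Ye^Y)$. In either set, prescribing the first $i$ coefficients leaves a proportion at most $e^{-ni}=t^{\ka i}$. So $\pi(\mathcal B)$ and $\pi(\mathcal C)$ are $(\de,\ka,e^{O(\ka n)})$-sets. As $\ka n=O(nJ^{-1}\log J)$, we may take this constant to be $K$.

Both $\mathcal A_j$ and $\mathcal A_j+2$ lie in $\mathcal A_{j+1}$. So $\gtrsim|\mathcal A_j|$ points of $\pi(\mathcal A_{j+1})$ lie in one interval $v[1,2]$ with $1\leq|v|\lesssim1$. Divide these points by $v$ to form $A$. Take $B\subset[1,2]$ to be a translate of a proportion $\gtrsim1$ of $\pi(\mathcal B)/v$. Take $C\subset[1,2]$ to be a dilate, by a factor of modulus $\sim1$, of a proportion $\gtrsim1$ of $\pi(\mathcal C)$. These sets are $\de$-separated, $B$ and $C$ are non-concentrated with constant $\lesssim K$, and
\[
|A|\leq\de^{-1/2},\qquad\cn{A+B}+\cn{AC}\lesssim|\mathcal A_{j+2}|\lesssim K|A|.
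\]

\step{4}{Adjusting the size of $A$}
Choose $\de_1$ so that $\de_1^{-\sg}$ is an integer and $\de_1^{1-\sg}$ is a small constant multiple of $\de|A|$, up to a factor of $2$. Then $\de_1^{2(1-\sg)}\leq\de$, and in particular $\de_1\leq\de$. Replace each of $A,B,C$ by a maximal $\de_1$-separated subset of its $\de$-neighbourhood in $[1,2]$. Discard points from $A$, keeping a proportion $\gtrsim1$, so that $|A|=\de_1^{-\sg}$. The non-concentration and expansion bounds now hold at scale $\de_1$, with constant
\[
\lesssim K\leq\de_1^{-O((1-\sg)\ka^3\log^2(1/\ka))}.
\]
This proves the theorem.\qed

\end{document}
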